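\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}
\newtheorem{question}{Question}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Sch}{\mathfrak{S}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\eps}{\varepsilon}
\newcommand{\df}{\operatorname{def}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}
\title{The colored five-vertex model and the largest Schubert polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute the free energy of reduced pipe dreams, a five-vertex model with colored paths, in terms of harmonic measure on a cylinder. We prove that $n^{-2}\log_2\max_{w\in S_n}\Sch_w(1,\dots,1)$ converges, answering a question of Stanley. The limit is strictly larger than the value $0.2932\ldots$ given by layered permutations, and our free energy shows that it is at most $0.3081$.
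\end{abstract}

\section{Introduction}

A \emph{pipe dream} is a tiling of a region of the square grid with two tiles. The \emph{cross} joins the west side of a cell to the east side, and the south to the north. The \emph{bump} joins west to north and south to east. The tiles link up into North- and East-going paths, called \emph{pipes}, and the pipe dream is \emph{reduced} if no two pipes cross twice. We write $(i,j)$ for the cell $[i-1,i]\times[j-1,j]$ and identify a pipe dream with its set $P$ of crosses.

In the square of cells $[1,n]^2$, number the entry points $1,\dots,2n$ down the left side and then along the bottom. Number the exit points along the top and then down the right side. If $P$ lies in the \emph{staircase} $\{1\le i<j\le n\}$, the first $n$ pipes define a permutation $w\in S_n$. The \emph{Schubert polynomial} $\Sch_w$ is the sum of $\prod_{(i,j)\in P}x_{n+1-j}$ over the reduced $P$ with permutation $w$ \cite{BB,FK96}. Their number $\Upsilon_w=\Sch_w(1,\dots,1)$ is the degree of the matrix Schubert variety of $w$ \cite{KM}. Let
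$$U_n=\max_{w\in S_n}\Upsilon_w,\qquad V_n=\sum_{w\in S_n}\Upsilon_w,\qquad\text{so that}\quad U_n\le V_n\le n!\,U_n.$$

Stanley \cite{Stanley} asked whether $n^{-2}\log_2U_n$ converges, and showed that its limit points lie in $[\frac14,\frac12]$. Merzon and Smirnov \cite{MS} conjectured that the maximum is attained at a \emph{layered} permutation, that is, a direct sum of decreasing blocks. Morales, Pak and Panova \cite{MPP} found the maximum over layered permutations to be $e^{\gamma_0n^2+o(n^2)}$, where $\gamma_0/\log2=0.29323\ldots$. The best upper bound known to us, $0.3774\ldots$, comes from a comparison with alternating sign matrices \cite{LLS,Weigandt,MPPY}. Recently Anderson, Panova and Petrov \cite{APP} found a counterexample to the conjecture of \cite{MS} at $n=17$. Their simulations suggested that the growth rate is nevertheless $\gamma_0$.

In this paper we prove that $\gamma=\lim n^{-2}\log U_n$ exists and that
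\be\label{main}
\gamma_0<\gamma\le\tfrac12f(1),\qquad\text{where}\quad f(z)=\frac2\pi\int_0^\infty\frac{K_0(2t)}{I_0(2t)}\,\frac{\sin zt}{t}\,dt
\ee
and $I_0,K_0$ are the modified Bessel functions. Numerically $f(1)\approx0.42709$, so $0.2932<\gamma/\log2<0.3081$. In particular layered permutations miss the maximum by a factor $e^{cn^2}$. We do not determine the value of $\gamma$. We do find the exact constant when all but $m$ of the variables are set to zero, for $\log n\ll m\ll n$ (Corollary \ref{few}).

\paragraph{The colored five-vertex model.}
Give each pipe its entry number as a color. A pipe dream is reduced exactly when, at every cross, the horizontal pipe has the smaller color. The pipes with color above any given threshold then form a five-vertex configuration. We give a cross at $(i,j)$ the weight $\alpha_i+\beta_j>0$, where the sequences $\alpha,\beta$ have periods $m_1,m_2$, and we give bumps weight $1$. We show that the free energy of this model is the average of $f(\alpha_i+\beta_j)$ over a fundamental domain.

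The plan of this computation is taken from the work of Kenyon and Prause \cite{KP} on the uncolored model. They use the commutation of transfer matrices, in both lattice directions, to write the free energy as an average over vertices. All the terms are controlled by a single complex coordinate, in which the limit shape problem becomes a problem about harmonic functions. In our setting each color has its own coordinate, again shared by all rows, and the harmonic functions are the axially symmetric ones in $\R^3$.

There are two further ingredients. The first is a way to glue pipe dreams, although being reduced is not a local condition. We control the number of double crossings by finitely many five-vertex height functions. This identifies the free energy of the plane with that of the cylinder, and it also gives the existence of $\gamma$. The scheme of cutting into blocks and dilating is that of Cohn, Kenyon and Propp \cite{CKP} and of Basu, Ganguly and Sly \cite{BGS}. The second ingredient is an exchange of pipes between adjacent layers, which gives $\gamma>\gamma_0$.

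\section{Background}

\subsection{Height functions}

Let $P\subset[1,n]^2$ be any pipe dream. To \emph{sort} $P$, visit each cell after its west and south neighbors, and change a cross to a bump whenever the color arriving from the west is larger than the color arriving from the south. Call the result $P^\circ$. Two pipes exchange the horizontal and vertical roles at consecutive crossings, so $P^\circ$ is reduced. If $P$ is reduced then $P^\circ=P$. The permutation $w_P\in S_{2n}$ of $P^\circ$ is known as the Demazure product of $P$, and it has $\ell(w_P)=|P^\circ|$ inversions. The \emph{defect} of $P$ is $\df(P)=|P|-|P^\circ|$.

For $0\le c\le2n$ and a lattice point $(x,y)$, let $G_c(x,y)$ be $y$ plus the number of pipes of $P^\circ$ with color at most $c$ which pass to the northwest of $(x,y)$. Write $r_w(c,d)=\#\{i\le c:w(i)\le d\}$. Then
\be\label{bdry}
G_c(x,y)-y=\begin{cases}\min(c,\,n+x-y)&\text{on the left and bottom sides,}\\ r_{w_P}(c,\,n+x-y)&\text{on the top and right sides.}\end{cases}
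\ee
A step east increases $G_c$ by $1$ if it crosses a color $\le c$, and a step north increases it by $1$ if it crosses a color $>c$. Otherwise $G_c$ does not change. Checking the two tiles gives
\be\label{lpp}
G_c(i,j)=\max\{G_c(i-1,j),\ G_c(i,j-1),\ G_c(i-1,j-1)+\mathbf 1_{(i,j)\notin P}\}.
\ee
Consider lattice paths with steps east, north and northeast, and let the \emph{score} of a path be its number of northeast steps across bumps of $P$. By \eqref{lpp}, the increment of $G_c$ along a path is at least its score. Equality holds for some path from the left or bottom side to any given point. This description of the Demazure product is well known, see \cite{KM,Tiskin}.

We extend $G_c$ to be affine on the two triangles into which a cell is cut by its rising diagonal. Its partial derivatives lie in $[0,1]$, and in a bump they add up to $1$.

\begin{lemma}\label{restrict}
The restriction of a reduced pipe dream to a rectangle is reduced. The defect of $P$ is the least number of crosses whose deletion makes $P$ reduced. Consequently $\df(P)\ge\sum_R\df(P\cap R)$ for any collection of disjoint rectangles $R$.
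\end{lemma}

\begin{proof}
A pipe meets a rectangle in a connected set, which gives the first claim. If $P'\subset P$ is reduced then $r_{w_P}\le r_{w_{P'}}$ by \eqref{bdry} and \eqref{lpp}. Thus $w_P\ge w_{P'}$ in the Bruhat order and $|P^\circ|\ge|P'|$. For the last claim, restrict $P^\circ$ to each rectangle.
\end{proof}

The next lemma is a discrete form of the monotonicity of Kendall's $\tau$.

\begin{lemma}\label{length}
If $W,W'\in S_N$ and $r_W(c,d)\le r_{W'}(c,d)+\eta_c$ for all $c,d$, then $\ell(W)\ge\ell(W')-2\sum_{c=1}^N\eta_c-N$.
\end{lemma}

\begin{proof}
Let $B(u,v)=\sum_cr_u(c,v(c))$, so that $B(u,u)=\binom{N+1}2-\ell(u)$. The sets of pairs $A=\{(i,c):i\le c\}$ and $E=\{(i,c):u(i)>v(c)\}$ satisfy $|A|=|E|+N$. Hence
$$B(u,v)=|A\setminus E|=N+|E\setminus A|\le N+B(v,u).$$
With $\eta=\sum\eta_c$ we get
$$B(W,W)\le B(W',W)+\eta\le B(W,W')+N+\eta\le B(W',W')+N+2\eta.\qedhere$$
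\end{proof}

\subsection{Free energy}

Let $Z_n$ be the total weight of the reduced pipe dreams in $[1,n]^2$. It is nondecreasing in $n$, and $Z_{kn}\le Z_n^{k^2}$ when $m_1m_2$ divides $n$. So the \emph{free energy}
$$F(\vec\alpha,\vec\beta)=\lim_{n\to\infty}n^{-2}\log Z_n$$
exists, and equals the infimum over multiples $n$ of $m_1m_2$.

Now roll the lattice into a cylinder of circumference $L\ge3$, a multiple of $m_1$. A \emph{state} is a bijective coloring of the $L$ vertical edges entering a row by $1,\dots,L$. The transfer matrix $T_\beta$ sums the weights of all rows, with parameter $\beta$, in which at least one tile is a bump and the horizontal color is the smaller one at every cross. Let $\lambda_L(\vec\alpha,\vec\beta)$ be $1/(Lm_2)$ times the logarithm of the spectral radius of $T_{\beta_1}\cdots T_{\beta_{m_2}}$.

Let $Y_{L,H}$ be the total weight, per period, of the reduced $L$-periodic pipe dreams in the strip $\Z\times[1,H]$ which have a bump in every row. Then
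\be\label{YT}
Y_{L,H}\le\langle\mathbf 1,T_{\beta_1}\cdots T_{\beta_H}\mathbf 1\rangle\le L!\,Y_{L,H}.
\ee
Indeed, a pipe dream counted by the transfer matrices is reduced. Conversely, in a reduced one the horizontal pipe at a cross has a larger total displacement to the right than the vertical pipe. So we may color the $L$ classes of pipes in order of decreasing displacement. In particular $\lambda_L=\lim_{H\to\infty}(LH)^{-1}\log Y_{L,H}$.

\subsection{The affine nil-Coxeter algebra}

This algebra has generators $u_d$, $d\in\Z/L\Z$, which satisfy $u_d^2=0$ and the braid and commutation relations of the affine symmetric group. It has a basis $u_w$ indexed by affine permutations. We let $u_d$ act on states, from the right, by exchanging the colors at $d$ and $d+1$ if the first is smaller, and by $0$ otherwise. Every $u_w$ acts by a nonzero matrix, as we see by coloring in order of decreasing displacement.

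For a proper subset $A\subset\Z/L\Z$ let $u_A$ be the product of the $u_d$, $d\in A$, with $u_d$ placed before $u_{d+1}$. Let $\bh_k=\sum_{|A|=k}u_A$ for $0\le k<L$. We use the following known results.

\begin{proposition}\label{known}
\begin{enumerate}
\item[(i)] \cite{Lam06} The elements $\bh_k$ commute.
\item[(ii)] \cite{Lam08,LM} If the partition $\lambda$ fits in an $a\times b$ rectangle with $a+b\le L$, then $\bs_\lambda=\det(\bh_{\lambda_i-i+j})$ is a nonzero combination of the $u_w$ with nonnegative coefficients.
\item[(iii)] \cite{BBTZ} If $a+b=L$, then $\bs_{(b^a)}$ is the sum of $u_w$ over the $\binom La$ affine permutations which move $a$ residue classes by $+b$ and the remaining classes by $-a$.
\end{enumerate}
\end{proposition}

Part (ii) is the positivity of noncommutative $k$-Schur functions, with $k=L-1$, for shapes whose $k$-Schur function is a Schur function.

\section{Commuting transfer matrices}

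\begin{lemma}\label{comm}
For fixed $\vec\alpha$ the matrices $T_\beta$ are irreducible and commute. Consequently
$$\lambda_L(\vec\alpha,\vec\beta)=\frac1{m_2}\sum_{j=1}^{m_2}\lambda_L(\vec\alpha,\beta_j).$$
\end{lemma}

\begin{proof}
A row of bumps acts as the rotation $\Theta$ by one step, and a row with one cross acts as some $u_d\Theta$. By induction on $L$, the moves $u_d$ lead from any cyclic order of the colors to any other. To see this, arrange the colors $2,\dots,L$ first, advancing color $1$ whenever it is in the way, and then advance color $1$ to its place. This gives irreducibility.

On $\R^L\otimes\R^L$ let $u(c\otimes c')=c'\otimes c$ if $c<c'$, and $0$ otherwise. The operator $R(z)=1+zu$ takes the west and south colors of a cell of weight $z$ to its north and east colors. It has inverse $R(-z)$. From $u^2=0$ and the braid relation we get the Yang--Baxter equation of \cite{FK96},
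$$R_{12}(z)R_{23}(z+z')R_{12}(z')=R_{23}(z')R_{12}(z+z')R_{23}(z).$$
The matrix $T_\beta$ is the trace, over the horizontal color, of the product of the $R(\alpha_i+\beta)$ along a row. A row of crosses does not contribute to this trace, since no color is smaller than $1$. The difference of the weights in two rows does not depend on $i$. So we can pull $R(\beta-\beta')$ once around the cylinder in the usual way, and $T_\beta T_{\beta'}=T_{\beta'}T_\beta$. Commuting irreducible nonnegative matrices have the same Perron vector, so their leading eigenvalues multiply.
\end{proof}

\subsection{The leading eigenvalue}

Suppose that all crosses have the same weight $z>0$. The transfer matrix is then $\sum_kz^k\bh_k\Theta$. Its Perron vector is an eigenvector of $\Theta$ with eigenvalue $1$, and of each $\bh_k$ and $\bs_\lambda$. Call these eigenvalues $h_k$ and $s_\lambda$. The leading eigenvalue is $h(z)=\sum_{k<L}h_kz^k$.

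By Proposition \ref{known}(ii), $s_\lambda>0$ for all the shapes allowed there. A term in (iii) acts nontrivially on a state only if the classes moving by $+b$ carry the colors $1,\dots,a$. Hence $\bs_{(b^a)}$ acts as $\Theta^b$, and
\be\label{rect}s_{(b^a)}=1\qquad\text{if } a+b=L.\ee

\begin{lemma}\label{recurrence}
There are real numbers $x_1\ge\dots\ge x_L$ such that the polynomials defined by $p_{-1}=0$, $p_0=1$ and
\be\label{three}p_a(z)=(z+x_a)p_{a-1}(z)+p_{a-2}(z)\ee
have nonnegative coefficients, and $p_{L-1}=h$, $p_L=z^L$.
\end{lemma}

\begin{proof}
Write $1/h(z)=\sum_k(-1)^ke_kz^k$, and let $\mathcal L(p)$ be the coefficient of $z^{L-1}$ in $p(z)/h(z)$. By the dual Jacobi--Trudi identity and \eqref{rect}, the Hankel determinants of $\mathcal L$ are
$$\Delta_a=\det(\mathcal L z^{i+j})_{0\le i,j<a}=(-1)^{a(L-1)+\binom a2},\qquad 0\le a\le L.$$
So $\mathcal L$ has monic orthogonal polynomials $p_0,\dots,p_L$. Their recurrence has the form \eqref{three} because $\Delta_{a+1}\Delta_{a-1}/\Delta_a^2=-1$. The polynomial $h$ is monic by \eqref{rect}, and orthogonality is immediate for $p_{L-1}=h$ and $p_L=z^L$. For $a<L$, Cramer's rule gives
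$$p_a(z)=\sum_{k=0}^as_{(a^{L-1-a},\,k)}\,z^k,$$
which has positive coefficients.

It remains to order the $x_a$. Let $A_a=p_a(0)/p_{a-1}(0)$, with $A_0=\infty$. Then $x_a=A_a-1/A_{a-1}$ and $A_L=0$. So it suffices to show that $p_a(0)$ is log-concave for $0\le a<L$.

Let $\tau(a,b)=s_{(b^a)}$, so that $p_a(0)=\tau(L-1-a,a)$. The Desnanot--Jacobi identity reads
$$\tau(a,b)^2=\tau(a-1,b)\tau(a+1,b)+\tau(a,b-1)\tau(a,b+1),\qquad 0<a+b<L,$$
where $\tau=1$ on the axes and $\tau=0$ beyond them. Put $t(a,b)=\tau(a+1,b)/\tau(a,b+1)$ for $a,b\ge0$ and $a+b<L$, with $t(a,-1)=0$ and $t(-1,b)=\infty$. For $a+b\le L-2$ we have
$$\frac{t(a+1,b)+t(a,b-1)}{t(a,b)}=\frac{t(a,b)}{t(a-1,b)}+\frac{t(a,b)}{t(a,b+1)}.$$
Indeed, by the identity at $(a+1,b)$ and at $(a,b+1)$, both sides are equal to $\frac{\tau(a+1,b)\tau(a,b+1)}{\tau(a,b)\tau(a+1,b+1)}$. Thus $t(a,b)^2$ is an increasing function, homogeneous of degree two, of the four neighboring values of $t$.

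Let $\mu$ be the maximum of $t(a+1,b-1)/t(a,b)$ over $a\ge0$, $b\ge1$, $a+b<L$, and suppose $\mu>1$. Take a maximizer with $a+b$ as large as possible. Since $t=1$ on the line $a+b=L-1$, we have $a+b\le L-2$. Each neighboring value at $(a+1,b-1)$ is at most $\mu$ times the corresponding value at $(a,b)$. The inequality is strict for the two neighbors on the next diagonal. This gives $\mu^2<\mu^2$, a contradiction. So $\mu\le1$, which on the line $a+b=L-2$ is the required log-concavity.
\end{proof}

\begin{rmk}
The link between the $\bh_k$, totally positive Toeplitz matrices and nilpotent tridiagonal matrices is due to Peterson, Rietsch \cite{Rietsch}, and Lam and Shimozono \cite{LS}; see also \cite{LT}. The equation for $t$ is the critical point equation of Givental \cite{Givental}. What we need in addition is the limit $L\to\infty$.
\end{rmk}

\subsection{Harmonic functions}

Use cylindrical coordinates $(x,r)$ on $\R^3$. The axially symmetric harmonic polynomials are
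$$\mathcal H_k(x,r)=\frac1\pi\int_0^\pi(x+ir\cos\phi)^k\,d\phi.$$
Let $\nu$ be the law of the $x$-coordinate of the point where Brownian motion, started at the origin, leaves the cylinder $r<2$. It has exponential tails. Optional stopping, applied to $\mathcal H_k$ and to $e^{itx}I_0(tr)$, gives
\be\label{nu}\int\mathcal H_k(x,2)\,d\nu=0\quad(k\ge1),\qquad\int e^{itx}\,d\nu=\frac1{I_0(2t)}.\ee

The recurrence \eqref{three} with $x_a$ frozen has branch points at $-z=x_a\pm2i$. We regard $x_a+2i$ as the complex coordinate of the $a$-th color. The next proof shows that these points fill the boundary of the cylinder according to harmonic measure.

\begin{proposition}\label{eigen}
For every $z>0$ we have $L^{-1}\log h(z)\to f(z)$ as $L\to\infty$.
\end{proposition}

\begin{proof}
Let $J$ be the tridiagonal matrix with diagonal $x_1,\dots,x_L$, with $1$ above the diagonal and $-1$ below. Then $\det(z+J)=p_L=z^L$, so $\operatorname{tr}J^k=0$ for all $k\ge1$.

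The entry $(J^k)_{aa}$ is $x_a^k$ plus a bounded number of monomials of degree at most $k-2$ in the $x_b$ with $|b-a|\le k$. For even $k$ this gives $\sum x_a^k\le C_k\sum(1+x_a^{k-2})$. By induction all moments of $\nu_L=\frac1L\sum\delta_{x_a}$ are bounded. In particular $\max|x_a|=O(L^\eps)$ for every $\eps>0$. Since the $x_a$ are ordered, $\sum|x_{a+1}-x_a|=O(L^\eps)$ as well.

We may therefore replace each $x_b$ by $x_a$ in $(J^k)_{aa}$, with total error $o(L)$. For $k<a<L-k$ the result is the constant term in $y$ of $(x_a+y-y^{-1})^k$, which is $\mathcal H_k(x_a,2)$. Hence $\int\mathcal H_k(x,2)\,d\nu_L\to0$ for all $k\ge1$. The $\mathcal H_k$ are monic in $x$, so by \eqref{nu} the moments of $\nu_L$ converge to those of $\nu$. Thus $\nu_L\to\nu$ weakly.

Define $\rho_a>0$ by $\rho_a-\rho_a^{-1}=z+x_a$. The $\rho_a$ are nonincreasing and $|\log\rho_a|=O(\log L)$. Let $q_a=\rho_ap_a(z)+p_{a-1}(z)$. By \eqref{three}, $q_a=\rho_a(\rho_ap_{a-1}+p_{a-2})$. Since the $p_a(z)$ are positive, we get $q_1=\rho_1^2$ and
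$$\frac{\rho_a}{\rho_{a-1}}\,q_{a-1}\le\frac{q_a}{\rho_a}\le q_{a-1}.$$
So $q_L/\prod_a\rho_a$ lies between $\rho_L$ and $\rho_1$. Also $q_L=\rho_Lz^L+h(z)$ lies between $h(z)$ and $(1+z\rho_L)h(z)$. Therefore
$$\frac1L\log h(z)=\frac1L\sum_a\log\rho_a+o(1)\longrightarrow\int\operatorname{arcsinh}\frac{z+x}2\,d\nu(x).$$
Finally $\operatorname{arcsinh}\frac y2=\frac2\pi\int_0^\infty K_0(2t)\frac{\sin yt}t\,dt$, and \eqref{nu} turns the limit into $f(z)$.
\end{proof}

\begin{rmk}
Ward \cite{Ward} observed that the continuum limit of the Toda chain is linearized by the axially symmetric Laplace equation. Here $f'(z)$ is the electrostatic potential of the measure $\nu$, spread over the cylinder, at the point $z$ of the axis.
\end{rmk}

\subsection{Free energy}

To use Lemma \ref{comm} in both directions we need to return from the cylinder to the plane. The following is proved in Section \ref{periodize}, without using the results of this section.

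\begin{proposition}\label{cylinder}
We have $\lambda_L(\vec\alpha,\vec\beta)\to F(\vec\alpha,\vec\beta)$ as $L\to\infty$ through the factorials.
\end{proposition}

\begin{theorem}\label{free}
The free energy of reduced pipe dreams with weights $\alpha_i+\beta_j$ is
$$F(\vec\alpha,\vec\beta)=\frac1{m_1m_2}\sum_{i=1}^{m_1}\sum_{j=1}^{m_2}f(\alpha_i+\beta_j).$$
In particular an $n\times n$ square has $e^{f(1)n^2+o(n^2)}$ reduced pipe dreams.
\end{theorem}

\begin{proof}
By Lemma \ref{comm} and Proposition \ref{cylinder}, $F(\vec\alpha,\vec\beta)$ is the average over $j$ of $F(\vec\alpha,\beta_j)$. Reflection in the diagonal preserves the two tiles and exchanges rows with columns. So $F(\vec\alpha,\beta_j)$ is in turn the average over $i$ of $F(\alpha_i,\beta_j)$. The last quantity is $f(\alpha_i+\beta_j)$ by Proposition \ref{eigen}.
\end{proof}

\begin{corollary}\label{few}
Fix $z>0$. If $m/\log n\to\infty$ and $m/n\to0$, then
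$$\frac1{mn}\log\max_{w\in S_n}\Sch_w(\underbrace{z,\dots,z}_m,0,\dots,0)\longrightarrow f(z).$$
\end{corollary}

\begin{proof}
Since $\log n!=o(mn)$ we may replace the maximum by the sum. This is the partition function of the top $m$ rows of the staircase. Covering these rows by large squares of fixed size gives the upper bound. The rows contain a rectangle with sides $m$ and $n-m$. Reflect it in the diagonal and fill it with one period of a pipe dream counted by $Y_{m,n-m}$. By \eqref{YT} the total weight is at least $h(z)^{n-m}/m!$, where $h$ is taken at $L=m$. Now apply Proposition \ref{eigen}.
\end{proof}

\section{The largest Schubert polynomial}

Below $o_\eps(1)$ denotes a quantity which tends to $0$ with $\eps$, at a rate depending only on the weights. We use the fact that a set of size $N$ has $e^{o_\eps(1)N}$ subsets of size at most $C\sqrt\eps N$.

\subsection{Dilation}

Let $n=KL$ and cut $[1,n]^2$ into $K^2$ \emph{blocks} of side $L$, each labeled good or bad. Let $\G$ be a family of reduced pipe dreams in $[1,n]^2$, with a chosen member $P_0$. A \emph{patch} for a good block $Q$ is a restriction $P\cap Q$, with $P\in\G$, in which the last column has been changed to bumps.

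A \emph{$k$-mosaic} is a pipe dream in $[1,kn]^2$ made as follows. The dilate of each good block $Q$ is filled with a $k\times k$ array of patches for $Q$, chosen arbitrarily. In the dilate of a bad block, each cell of $P_0$ is replaced by $k\times k$ cells of the same type.

\begin{lemma}\label{mosaic}
Let $1/\eps$ be an integer. There is an $n_0$ such that the following holds for all large multiples $n$ of $n_0$. Any family of reduced pipe dreams in $[1,n]^2$ can be split into at most $e^{\eps n^2}$ classes. Each class $\G$ has an integer $K\le n_0$, with $L=n/K$ a multiple of $m_1m_2$, and a set of at most $2\eps K^2$ bad blocks which includes the diagonal ones. For every $k$, every $k$-mosaic of $\G$ has defect at most $80\eps(kn)^2$.
\end{lemma}

\begin{proof}
To $P$ we associate the map
$$\Phi_P(x,y)=\big(n^{-1}G_c(nx,ny)\big)_{c=0,\,\eps n,\,2\eps n,\,\dots,\,2n}$$
on $[0,1]^2$. These maps lie in a set of uniformly Lipschitz maps which is compact in the sup norm and does not depend on $n$. Each $\Phi$ in this set is differentiable almost everywhere. So there is a $K=K(\Phi)\ge1/\eps$ such that $\Phi$ is within $\eps/K$ of an affine map on all but $\eps K^2$ of the grid squares of side $1/K$. Cover the compact set by finitely many balls, with centers $\Phi$ and radii $\eps/K(\Phi)$. Let $n_0$ be a common multiple of $1/\eps$ and of the corresponding numbers $m_1m_2K(\Phi)$.

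We classify $P$ by a ball containing $\Phi_P$ and by the number of crosses in each block. The number of classes is polynomial in $n$. Call a block bad if it is exceptional for the center of the ball, or diagonal. For a good block $Q$ and $c\in\eps n\Z$, the functions $G_c$ of all members of the class are then within $2\eps L$ of a single affine function $a_{Q,c}$ on $Q$.

Let $\widetilde P$ be a $k$-mosaic, with height functions $\widetilde G$. Fix $c\in\eps n\Z$ and let $g(v)=kG_c(v/k)$, where $G_c$ belongs to $P_0$. By \eqref{bdry}, $g=\widetilde G_{kc}$ on the left and bottom sides. We bound the score of a path in $\widetilde P$ by the increment of $g$. The path passes through at most $2K$ dilated blocks and at most $2Kk$ patches.

In a bad block the score is at most the increment of $g$, because the partial derivatives of $g$ are nonnegative and add up to $1$ in each bump. In a patch coming from $P\in\G$, the changed column adds at most $1$ to the score. So a piece of path with displacement $\xi$ scores at most
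$$\nabla a_{Q,c}\cdot\xi+4\eps L+1\le\nabla a_{Q,c}\cdot\xi+5\eps L.$$
The sum of the terms $\nabla a_{Q,c}\cdot\xi$ over the patches of one block exceeds the increment of $g$ by at most $4\eps kL$. The total error is at most $10\eps kKL+8\eps kKL$, and therefore
$$\widetilde G_{kc}\le g+18\eps kn.$$

Let $W=w_{\widetilde P}$. Let $W'\in S_{2kn}$ be obtained from $w_{P_0}$ by replacing each entry with an increasing run of $k$ consecutive entries, so that $\ell(W')=k^2|P_0|$. On the top and right sides, our inequality says that $r_W(kc,d)\le r_{W'}(kc,d)+18\eps kn$. Rounding the first argument up to a multiple of $\eps kn$, we get $r_W\le r_{W'}+19\eps kn$ everywhere. By Lemma \ref{length},
$$\ell(W)\ge k^2|P_0|-76\eps(kn)^2-2kn.$$
Since $|\widetilde P|\le k^2|P_0|$, the lemma follows.
\end{proof}

Let $Z_Q$ be the total weight of the patches for $Q$. A member of $\G$ is determined by its patches, its bad blocks and the last columns of its good blocks. So for large $n$,
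\be\label{patches}
\sum_{Q\text{ good}}\log Z_Q\ge\log(\text{total weight of }\G)-C\eps n^2,
\ee
where $C$ depends only on the weights.

\subsection{From the plane to the cylinder}\label{periodize}

\begin{proof}[Proof of Proposition \ref{cylinder}]
Restriction to squares gives $Y_{L,kL}\le Z_L^k$, so $\lambda_L\le L^{-2}\log Z_L$, which tends to $F$. For the converse we find, for each $\eps$, an $L$ such that $\lambda_{rL}\ge F-o_\eps(1)$ for all $r\ge1$. Since $\lambda_L\ge0$ we may assume $F>0$.

Apply Lemma \ref{mosaic} to all reduced pipe dreams in a large square, and take a class of weight at least $e^{(F-\eps)n^2}$. Let $D_Q(k)$ be the largest defect of a $k\times k$ array of patches for $Q$. By Lemmas \ref{restrict} and \ref{mosaic}, $\sum_QD_Q(k)\le80\eps K^2(kL)^2$. So all but $80\sqrt\eps K^2$ of the good blocks satisfy
\be\label{DQ}D_Q(k)\le\sqrt\eps\,(kL)^2.\ee
By \eqref{patches} and the bound $\log Z_Q\le CL^2$, one of these blocks also has $\log Z_Q\ge(F-o_\eps(1))L^2$. Fix a block $Q$ which has both properties for infinitely many factorials $k$.

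Take any array of patches for $Q$, $r$ wide and $j$ high, and repeat it horizontally to fill a strip of height $H=jL$. Sort the strip, with colors increasing along the bottom. Every $L$-th column consists of bumps, so whether a cross survives depends only on the cells at most $HL$ columns to its left. The result is reduced and $rL$-periodic. Let $\theta$ be the number of crosses deleted per period.

For $k$ divisible by $r$ and $j$, a piece of the strip which is $k$ patches wide has defect at least $k\theta/r-O(1)$, with an error independent of $k$. Stack $k/j$ copies of this piece. Lemma \ref{restrict} and \eqref{DQ} give $\frac kj(k\theta/r-O(1))\le\sqrt\eps(kL)^2$. Letting $k\to\infty$ we find $\theta\le\sqrt\eps\,rjL^2$.

Thus sorting changes the weight of a period by a factor $e^{o_\eps(1)rjL^2}$, and each result has at most $e^{o_\eps(1)rjL^2}$ preimages. We obtain
$$Y_{rL,jL}\ge Z_Q^{rj}\,e^{-o_\eps(1)rjL^2}.$$
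Letting $j\to\infty$ finishes the proof.
\end{proof}

\subsection{Existence of the limit}

From now on all weights are $1$.

\begin{proposition}\label{exists}
The limit $\gamma=\lim n^{-2}\log V_n$ exists, and $\gamma\le\frac12f(1)$.
\end{proposition}

\begin{proof}
Let $\bar\gamma$ be the upper limit, and fix $\eps$. Since $V_n$ is nondecreasing, there are arbitrarily large multiples $n$ of $n_0$ with $\log V_n\ge(\bar\gamma-\eps)n^2$. Apply Lemma \ref{mosaic} to the reduced pipe dreams in the staircase and take the largest class. By \eqref{patches} it has at least $e^{(\bar\gamma-o_\eps(1))(kn)^2}$ distinct $k$-mosaics.

All of these lie in the staircase of size $kn$, because the blocks below the diagonal contain no crosses and the diagonal blocks are bad. Sorting a mosaic makes it reduced and deletes at most $80\eps(kn)^2$ crosses. Hence
$$\log V_{kn}\ge(\bar\gamma-o_\eps(1))(kn)^2\qquad\text{for all }k.$$
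By monotonicity the lower limit is at least $\bar\gamma-o_\eps(1)$.

For the upper bound, cover the staircase by $n^2/(2L^2)+O(n)$ squares of side $L$. Lemma \ref{restrict} gives $\gamma\le\frac12L^{-2}\log Z_L$, and we apply Theorem \ref{free}.
\end{proof}

\subsection{Layered permutations}

The \emph{level} of the cell $(i,j)$ is $d=n+i-j$. Reading a pipe dream by columns from left to right, each from the bottom up, we get a word in which a cross at level $d$ is the transposition $s_d$.

Let $w$ be the permutation which reverses $m+1,\dots,m+b$ and fixes everything else. Its reduced pipe dreams live in the \emph{band} of levels $m+1,\dots,m+b-1$. We show that crosses are rare near the two edges of the band.

\begin{lemma}\label{density}
In a uniformly random reduced pipe dream for $w$, all cells of the staircase at level $m+k$ have the same probability $\pi_k$ of being a cross. If $m\ge b/10$, then $\pi_k\le C\sqrt{k(b-k)}/b$ for an absolute constant $C$.
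\end{lemma}

\begin{proof}
The first claim is the rotation symmetry of \cite{PP}. A word $s_{m+k}R$ is a reduced word for $w$ if and only if $Rs_{m+b-k}$ is. So we may delete the first column, translate the rest by $(-1,-1)$, and write the deleted column into the empty top row, with levels reflected. This is a bijection on the reduced pipe dreams for $w$. Hence $(i,j)$ and $(i-1,j-1)$ have the same probability.

Let $d=m+k$ and $k'=b-k$. The divided difference of $\Sch_w$ in $x_d,x_{d+1}$ is $\Sch_{ws_d}$. Setting all variables to $1$, we see that $\Upsilon_{ws_d}/\Upsilon_w$ is the expected exponent of $x_d$ minus that of $x_{d+1}$. The row of $x_d$ has one cell at each level $\ge d$, so $\Upsilon_{ws_d}/\Upsilon_w=\pi_k$.

A dominant permutation of shape $\lambda$, preceded by $m$ fixed points, has $\Upsilon$ equal to the number of plane partitions of shape $\lambda$ with entries at most $m$ \cite[Theorem 2.1]{FK97}. The shape of $w$ is $(b-1,\dots,1)$, and that of $ws_d$ has the $k$-th corner removed. So $\pi_k$ is the probability that $m$ uniformly random noncrossing Dyck paths of length $2b$ all avoid $(2k,0)$. By the Lindstr\"om--Gessel--Viennot lemma,
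$$\pi_k=\frac{\det(C_{b+i+j}-C_{k+i}C_{k'+j})_{0\le i,j<m}}{\det(C_{b+i+j})_{0\le i,j<m}},$$
where $C_j=4^j\,\frac2\pi\int_0^1x^{j-1/2}(1-x)^{1/2}dx$ are the Catalan numbers.

The numerator is a rank one perturbation of the denominator. Let $J_j$ be the Jacobi polynomials for the weight $\frac2\pi x^{b-1/2}(1-x)^{1/2}$ on $[0,1]$. Then
$$1-\pi_k=\sum_{j<m}t_j,\qquad t_j=\frac{\langle x^{-k},J_j\rangle\langle x^{-k'},J_j\rangle}{\langle J_j,J_j\rangle}.$$
The Rodrigues formula and $j$ integrations by parts give
$$t_j=\frac2\pi\,\frac{\Gamma(k+\frac12)\Gamma(k'+\frac12)}{\Gamma(k)\Gamma(k')}\cdot\frac{\Gamma(j+\frac32)\Gamma(j+b+1)}{\Gamma(j+1)\Gamma(j+b+\frac12)}\cdot\frac{2j+b+1}{(j+k)(j+k+1)(j+k')(j+k'+1)}.$$
The number of plane partitions of shape $\lambda$ is a polynomial in $m$ of degree $|\lambda|$. So $\pi_k\to0$ as $m\to\infty$, and $\pi_k=\sum_{j\ge m}t_j$. For $j\ge b/10$ we have $t_j\le C\sqrt{kk'}\,j^{-2}$, and the bound follows.
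\end{proof}

\begin{proposition}\label{strict}
We have $\gamma>\gamma_0$.
\end{proposition}

\begin{proof}
By \cite[Theorem 1.1]{MPP} there are layered $w\in S_n$ with $\log\Upsilon_w=\gamma_0n^2+o(n^2)$ whose last two blocks have sizes asymptotic to $\kappa(1-\kappa)n$ and $(1-\kappa)n$, where $\kappa=0.4331\ldots$. A uniformly random reduced pipe dream $P$ for $w$ is a union of independent pipe dreams, one in each band. Lemma \ref{density} applies to the last two bands. Let $e$ be the empty level between them.

Fix a small $\delta>0$ and let $D=\lfloor\delta n\rfloor$. The \emph{window} is the set of cells in the first $2D$ columns whose level is within $3D$ of $e$. Let $\omega$ be the number of crosses of $P$ in the window. By Lemma \ref{density} and Markov's inequality, at least half of the $P$ have $\omega\le C\delta^{1/2}D^2$. We keep only these.

Take a $D\times D$ square of crosses in the first $D$ columns, with its diagonal at level $e$. Slide each cross $(i,j)$ to $(i+t_{ij},j+t_{ij})$, where $0\le t_{ij}\le D$ is weakly increasing in $i$ and $j$. This gives a reduced pipe dream $X$ inside the window. It exchanges the positions $e-D+1,\dots,e$ with $e+1,\dots,e+D$, keeping the order within each group. By MacMahon's formula the number of such $X$ is
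$$\prod_{i,j=1}^D\frac{D+i+j-1}{i+j-1}\ge(3/2)^{D^2}.$$
After $X$, the colors still increase along the positions $\le e$ and along the positions $>e$. Since $P$ does not use level $e$, the concatenated word $XP$ is reduced. Its permutation $W'$ has length $D^2+|P|$.

This word need not fit in the staircase, so we use the union $X\cup P$ in its place. Let $W\in S_n$ be the Demazure product of $X\cup P$. We claim that
\be\label{claim}r_W(c,d)\le r_{W'}(c,d)+\sqrt\omega\;\mathbf 1_{|c-e|<D}.\ee

For a word $R$, let $N^R(d)$ be the number of colors $\le c$ in positions $\le d$ after sorting along $R$. The letter $s_d$ replaces $N(d)$ by $\max\{N(d-1),N(d+1)-1\}$. This operation is monotone, commutes with adding constants, and lowers $N(d)$ by $0$ or $1$. In particular, inserting letters into a word can only lower $N$. If $|c-e|\ge D$ then $X$ leaves the initial $N$ unchanged. So $N^{X\cup P}\le N^P=N^{XP}$, which is \eqref{claim} in this case.

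Now let $|c-e|<D$. Let $P_1$ be the part of $P$ in the first $2D$ columns, and put $\varphi=N^X-N^{XP_1}$. This function is $1$-Lipschitz, and $\varphi(d)$ lies between $0$ and the number of crosses of $P_1$ at level $d$. We have $N^X(d)=d$ for $d\le e-D$ and $N^X(d)=c$ for $d\ge e+D$. So $\varphi$ is nondecreasing on the first range and nonincreasing on the second. Its maximum $\eta\le2D$ is therefore attained within $D$ of $e$, and
$$\eta^2\le\sum_{|d-e|\le3D}\varphi(d)\le\omega.$$
Thus $N^{X\cup P_1}\le N^X\le N^{XP_1}+\sqrt\omega$. Applying the remaining columns of $P$ to both sides proves \eqref{claim}.

By Lemma \ref{length}, for large $n$,
$$\df(X\cup P)\le D^2+|P|-\ell(W)\le4D\sqrt\omega+n\le C\delta^{1/4}D^2.$$
We can recover the pair $(X,P)$ from $(X\cup P)^\circ$ and three sets of cells. These are the deleted crosses, the crosses of $P$ in the window, and $X\cap P$. Each set has size at most $C\delta^{1/4}D^2$, so there are at most $\exp(C\delta^{1/4}\log(1/\delta)D^2)$ choices for them. Therefore
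$$\log V_n\ge\log\tfrac12\Upsilon_w+\big(\log\tfrac32-C\delta^{1/4}\log(1/\delta)\big)D^2.$$
For small $\delta$ the bracket is positive, and $\gamma>\gamma_0$.
\end{proof}

Since $U_n\le V_n\le n!\,U_n$, Propositions \ref{exists} and \ref{strict} combine to give our main result.

\begin{theorem}
The limit
$$\gamma=\lim_{n\to\infty}\frac1{n^2}\log\max_{w\in S_n}\Sch_w(1,\dots,1)$$
exists. It is strictly larger than the corresponding limit $\gamma_0\approx0.20326$ for layered permutations, and
$$\gamma\le\frac1\pi\int_0^\infty\frac{K_0(2t)}{I_0(2t)}\,\frac{\sin t}t\,dt\approx0.21355.$$
\end{theorem}

\section{Open questions}

\begin{question}
What is the value of $\gamma$? Our upper bound ignores the diagonal side of the staircase, which the pipes cannot cross, so we expect it to be strict.
\end{question}

\begin{question}
Do the maximizing permutations converge to a permuton? Lemma \ref{mosaic} gives the growth rate but says nothing about uniqueness.
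\end{question}

\begin{question}
With a separate magnetic field for each color, the right side of \eqref{rect} is no longer $1$. This suggests replacing the cylinder $r<2$ by a general solid of revolution. Can limit shapes of reduced pipe dreams be parameterized by the Green's functions of such solids, in the way that those of \cite{KP} are parameterized by planar harmonic functions?
\end{question}

\end{document}
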